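\documentclass[11pt]{amsart}
\usepackage[left=1in, right=1in, top=1.3in, bottom=1.3in]{geometry}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\Hh}{{\mathbb H}}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Fat}{\operatorname{Fat}}
\newcommand{\id}{\operatorname{id}}

\newcounter{main}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}[main]{Theorem}
\newtheorem{maincorollary}[main]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
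\numberwithin{equation}{section}

\title[Line fields for finitely renormalizable exponentials]{Absence of invariant line fields for finitely renormalizable exponentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p_\lambda(z)=\lambda\exp(z)$ be an exponential map whose periodic points are all repelling and whose singular value is non-periodic with respect to some Yoccoz puzzle. We show that $p_\lambda$ has no invariant line field, and hence is a limit of hyperbolic exponentials. The singular orbit may be unbounded and persistently recurrent, and nothing is assumed about the derivatives along it. This reduces density of hyperbolicity in the exponential family to maps that are renormalizable with respect to every puzzle. The proof rests on a priori bounds in which hyperbolic area takes the place of the modulus of an annulus.
\end{abstract}

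\maketitle

\section{Introduction}

The exponential maps $p_\lambda(z)=\lambda\exp(z)$, $\lambda\in\C^*$, are the limits of the unicritical polynomials $\lambda(1+z/d)^d$ as $d\to\infty$, and much of their theory has been found by following the polynomial theory through this limit. Devaney, Goldberg and Hubbard \cite{DGH} showed that hyperbolic components and certain parameter rays converge. Mukundan \cite{Muk} showed that every postsingularly finite exponential is a limit of postcritically finite unicritical polynomials with the same portrait. The central conjecture for all of these families is that hyperbolic maps are dense; see \cite{EL,RS}. Stable parameters are dense, and a stable component that is not hyperbolic would consist of maps with invariant line fields. The task is therefore to rule out such line fields.

For polynomials, the basic result in this direction is the theorem of Yoccoz that finitely renormalizable quadratic polynomials are rigid (\cite{Hub}; see also \cite{McM}). In higher degrees it was proved by Avila, Kahn, Lyubich and Shen \cite{AKLS}, using the a priori bounds of Kahn and Lyubich \cite{KL1,KL2}. The constants in these proofs depend on the degree, and give no information in the limit. Nor can the proofs be repeated for exponentials: puzzle pieces are unbounded, so the annulus between two nested pieces is always degenerate.

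The known results for exponentials need restrictions on the singular orbit. Devaney \cite{Dev} and Lyubich \cite{Lyu} showed that $\exp$ is unstable and has no invariant line field. Rempe and van Strien \cite{RvS} excluded line fields when the postsingular set is bounded, a condition that forces the singular value to be non-recurrent. Benini proved rigidity for Misiurewicz parameters \cite{Ben1}, and for combinatorially non-recurrent parameters with bounded postsingular set \cite{Ben2}. Instability is also known under growth or summability conditions on the derivatives along the singular orbit \cite{MS,UZ}. Recent Yoccoz-type results of Drach and Dudko, described in \cite{Dud}, concern transcendental maps without asymptotic values.

In this article we exclude line fields for all finitely renormalizable exponentials.

\subsection{Results}
A \emph{puzzle} for $p_\lambda$ is a set $\Gamma$ that consists of finitely many cycles of periodic dynamic rays together with their landing points, and that is disjoint from the orbit of the singular value $0$. The \emph{pieces of depth $m\geq0$} are the components of $\C\setminus p_\lambda^{-m}(\Gamma)$. We write $Y_m(z)$ for the one containing $z$, and $Y_m=Y_m(0)$. The singular value is \emph{periodic} with respect to $\Gamma$ if some iterate $p_\lambda^{\,p}(0)$ with $p\geq1$ lies in $Y_m$ for all $m$.

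We call $p_\lambda$ \emph{finitely renormalizable} if all of its periodic points are repelling and its singular value is non-periodic with respect to some puzzle. This is the form in which finite renormalizability enters the theorem of Yoccoz. Since polynomial-like renormalization is not available for exponentials, we take it as the definition.

\begin{maintheorem}\label{thm:A}
A finitely renormalizable exponential map has no invariant line field.
\end{maintheorem}

\begin{maincorollary}\label{cor:B}
Every finitely renormalizable parameter lies in the bifurcation locus of the exponential family, and is a limit of hyperbolic parameters. In a non-hyperbolic stable component, the singular value is periodic with respect to every puzzle.
\end{maincorollary}

The maps that remain are those with infinitely renormalizable combinatorics, together with those, if any, that have only repelling cycles but whose singular value has a bounded period over all puzzles. We do not treat these. We also do not prove the stronger statement, conjectured in \cite{RS}, that fibers are trivial.

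Instead of moduli, we compare hyperbolic metrics. Given simply connected domains $U\subset V\subsetneq\C$ with hyperbolic densities $\rho_U,\rho_V$, let
\[
u_{U,V}=\log\frac{\rho_U}{\rho_V}\;\geq 0\qquad\text{on }U.
\]
A lower bound for $u_{U,V}$ says that $U$ is everywhere narrow in $V$, but it allows $U$ to reach the boundary of $V$. In the following three lemmas, the singular value is non-periodic with respect to a fixed puzzle. The first one provides a starting point.

\begin{lemma}\label{lem:base}
The infimum of $u_{Y_m,Y_0}$ over $Y_m$ tends to $\infty$ as $m\to\infty$.
\end{lemma}

The hardest case, as for polynomials, is that of a persistently recurrent singular value (see Section~\ref{sec:children}). In Section~\ref{sec:nest} we define a nest of pieces $V_0\supset V_1\supset\cdots$ around $0$, and pieces $U_n(y)\subset V_n$ around certain points $y$ of the singular orbit, called $n$-clean. Our a priori bound is the following.

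\begin{lemma}\label{lem:apriori}
There is an absolute constant $\varepsilon_0>0$ with the following property. If $0$ is persistently recurrent, then for all sufficiently large $n$ and every $n$-clean point $y$, we have $u_{U_n(y),V_n}\geq\varepsilon_0$ on $U_n(y)$.
\end{lemma}

We prove this by bounding the hyperbolic area of the set where $u_{U_n(y),V_n}\leq1$. Two elementary facts replace the Covering Lemma and the Gr\"otzsch inequality: a cusp has finite area, and the $s$-neighborhood of any set in the hyperbolic plane has at least $e^s$ times its area. The strategy of showing that a degeneration at one level forces a larger one at an earlier level is due to Kahn and Lyubich \cite{KL2}. The nest is taken from the polynomial theory \cite{KSS,QY,TY}.

The two lemmas give pieces whose first child is very narrow, except near a bounded number of passages through the singular value. We call such pieces \emph{thin} (Definition~\ref{def:thin}).

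\begin{lemma}\label{lem:thin}
If $0$ is recurrent, there are $k$ and $D$ such that either there exist $(k,D)$-thin pieces of arbitrarily large depth, or there exists a $(k,D)$-thin piece with infinitely many children.
\end{lemma}

To deduce Theorem~\ref{thm:A} we blow up a line field at a Lebesgue point, in the manner of McMullen \cite{McM}. Here the infinite degree helps. Far in the left half-plane, an invariant line field is periodic on a very fine scale. This forces inverse branches to be almost affine over a long range of scales, which thin pieces do not permit.

\subsection{Organization of the paper}
Section~\ref{sec:background} collects what we need about exponential maps, hyperbolic metrics and puzzle pieces. Sections~\ref{sec:base}, \ref{sec:apriori} and \ref{sec:thin} contain the proofs of Lemmas~\ref{lem:base}, \ref{lem:apriori} and \ref{lem:thin}. We prove Theorem~\ref{thm:A} and Corollary~\ref{cor:B} in Section~\ref{sec:main}.

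\section{Background}\label{sec:background}

Throughout, fix a finitely renormalizable map $f=p_\lambda$ and a puzzle $\Gamma$ for which $0$ is non-periodic. We write $z_t=f^t(0)$.

\subsection{Dynamics of exponential maps}
Since all cycles are repelling, the Julia set of $f$ is $\C$ \cite{EL}. Hence, for every disk $\Delta$ and every compact set $K\subset\C^*$, we have $f^n(\Delta)\supset K$ for all large $n$. In particular, $f^n$ is not injective on $\Delta$ for large $n$. The set of escaping points has zero area \cite[Theorem~7]{EL}.

The dynamic ray at a periodic external address $\underline s=s_1s_2\ldots$ is an injective curve $\gamma_{\underline s}:(0,\infty)\to\C$ of escaping points such that
\begin{equation}\label{eq:ray}
f(\gamma_{\underline s}(t))=\gamma_{s_2s_3\ldots}(e^t-1),\qquad
\gamma_{\underline s}(t)=t-\log\lambda+2\pi i s_1+o(1)\quad(t\to\infty).
\end{equation}
Rays at different addresses are disjoint \cite{SZ}. If the singular value does not escape, all periodic rays land \cite{Rem}. We let $p$ denote a common period of the rays in $\Gamma$.

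An \emph{invariant line field} is a measurable function $\mu$ on $\C$ such that $|\mu|\in\{0,1\}$, the set $\{\mu\neq0\}$ has positive area, and $\mu=f^*\mu:=(\mu\circ f)\,\overline{f'}/f'$ almost everywhere. It is necessarily $2\pi i$-periodic.

\subsection{Hyperbolic geometry}
Hyperbolic metrics have curvature $-1$. We write $\dist_V$, $\area_V$ and $\B_V(y,R)$ for distance, area and balls in the hyperbolic metric of $V$. Euclidean distances and disks are written $\dist$ and $\D(z,r)$. We denote the right half-plane by $\Hh$, so that $\rho_\Hh(w)=1/\Re w$. For simply connected $V$,
\begin{equation}\label{eq:koebe}
\frac1{2\dist(z,\partial V)}\leq\rho_V(z)\leq\frac2{\dist(z,\partial V)}.
\end{equation}
By the Schwarz lemma,
\begin{equation}\label{eq:ball}
\B_V(y,2)\subset U\subset V\quad\Longrightarrow\quad \rho_U(y)\leq\coth(1)\,\rho_V(y)<\tfrac43\rho_V(y).
\end{equation}
Note that $u_{U,V}=u_{U,W}+u_{W,V}$ when $U\subset W\subset V$. We let
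\[
\Fat(U,V)=\{y\in U: u_{U,V}(y)\leq1\}.
\]

\begin{proposition}\label{prop:gain}
There is a function $R(\delta)$, defined for small $\delta>0$ and tending to $\infty$ as $\delta\to0$, such that for all simply connected $U\subset V\subsetneq\C$:
\begin{enumerate}
\item If $u_{U,V}(y)\leq\delta$, then $\Fat(U,V)$ contains the closure of $\B_V(y,R(\delta))$.
\item $\area_V\{u_{U,V}\leq\delta\}\leq e^{-R(\delta)}\area_V\Fat(U,V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Normalize $V=\D$ and $y=0$. The Riemann map $(\D,0)\to(U,0)$ has derivative of modulus at least $e^{-\delta}$ at $0$, so it is close to a rotation when $\delta$ is small. Thus $U$ contains a large hyperbolic ball about $0$, and (1) follows from \eqref{eq:ball}.

For (2), normalize $V=\Hh$. The map $a+ib\mapsto e^{-R}a+ib$ moves every point by the distance $R$ and multiplies area by $e^R$. For $R=R(\delta)$ it sends $\{u_{U,V}\leq\delta\}$ into $\Fat(U,V)$.
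\end{proof}

\subsection{Puzzle pieces and passages}
Since $f(\Gamma)\subset\Gamma$, two pieces are either disjoint or nested. Given a piece $W$ and $0\leq s\leq\dep W$, let $W^{(s)}$ be the piece of depth $\dep W-s$ that contains $f^s(W)$. We say that $s\geq1$ is a \emph{passage} of $W$ if $0\in W^{(s)}$. In that case $f:W^{(s-1)}\to W^{(s)}\setminus\{0\}$ is a universal covering, and $W^{(s-1)}$ is the full preimage of $W^{(s)}$. Otherwise $f:W^{(s-1)}\to W^{(s)}$ is a conformal isomorphism. All pieces are simply connected.

The iterates of $f$ cannot omit $\Gamma$ on a disk. Hence:
\begin{equation}\label{eq:small}
\begin{minipage}{0.85\textwidth}
Given a bounded set $K$ and $r>0$, no piece of sufficiently large depth contains a disk of radius $r$ centered in $K$.
\end{minipage}
\end{equation}

At a point at hyperbolic distance $D$ from $0$, write $\rho_{\D\setminus\{0\}}/\rho_\D=e^{\ell(D)}$. Explicitly, $e^{\ell(D)}=\sinh(h)/h$ with $h=\log\coth(D/2)$. So $\ell$ is decreasing, and $\ell(D)=O(e^{-2D})$ as $D\to\infty$. A point $y\in W$ is \emph{$D$-near} at a passage $s$ if $\dist_{W^{(s)}}(f^s(y),0)\leq D$, and \emph{$D$-far} otherwise.

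\begin{proposition}\label{prop:transfer}
Let $W$ be a piece with at most $k$ passages in $[1,t]$, where $t\leq\dep W$.
\begin{enumerate}
\item If $y\in W$ is $D$-far at all these passages, then $\rho_W\leq e^{k\ell(D)}(f^t)^*\rho_{W^{(t)}}$ at $y$. If moreover $U\subset W$ and $U'\subset W^{(t)}$ are pieces with $y\in U$ and $f^t(U)\subset U'$, then
\[
u_{U,W}(y)\geq u_{U',W^{(t)}}(f^t(y))-k\ell(D).
\]
\item Suppose that $f^t$ is injective on a measurable set $E\subset W$. Then the points of $E$ that are $D$-near at one of these passages form a set of $W$-area at most $C(k,D)$, a constant depending only on $k$ and $D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each step $W^{(s-1)}\to W^{(s)}$ is a local isometry, provided that we puncture the target at $0$ when $s$ is a passage. This gives the first inequality. The second follows, since $\rho_U\geq(f^t)^*\rho_{U'}$.

For (2), consider the points whose first near passage is $s$. There we have
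\[
\rho_W\leq e^{k\ell(D)}(f^s)^*\rho_{W^{(s)}\setminus\{0\}}.
\]
The map $f^s$ sends these points injectively into the closed ball of radius $D$ about $0$. In the metric of the punctured piece, this ball is a cusp of finite area depending only on $D$.
\end{proof}

\subsection{Children}\label{sec:children}
For $V=Y_m$, let $r(V)$ be the least $t\geq1$ such that $f^t(V)\cap V\neq\emptyset$. If $r(Y_m)=t\leq m$, then $z_t\in Y_{m-t}$. Since $0$ is non-periodic, it follows that $r(Y_m)\to\infty$.

We say that $0$ is \emph{recurrent} if its orbit returns to every $Y_m$. It then visits every $Y_m$ infinitely often. If $z_t\in V=Y_m$ for some $t\geq1$ and $Y_{m+t}$ has no passage before $t$, we call $Y_{m+t}$ a \emph{child} of $V$ of \emph{order} $t$. The first return of $0$ to $V$ yields a child, the \emph{first child}. A recurrent singular value is \emph{persistently recurrent} if every $Y_m$ has only finitely many children.

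The following facts are standard for unicritical polynomials; compare \cite{QY,TY}.

\begin{proposition}\label{prop:children}
Suppose that $0$ is recurrent, and let $V=Y_m$.
\begin{enumerate}
\item A child $W$ of order $t$ satisfies $r(W)\geq t$.
\item If $V$ has infinitely many children, then so does $Y_{m'}$ for every $m'\geq m$.
\item Suppose that $V$ has finitely many children, and let $q$ be their largest order. Then the singular orbit visits $V$ during every time interval $[T,T+q]$, and $q\geq2r(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If $0<s<t$ and $W^{(s)}$ meets $W$, then it contains $W$, so $s$ is a passage.

(2) Given a child of $V$ of order $t$, let $t'\geq t$ be minimal with $z_{t'}\in Y_{m'}$. The piece $Y_{m'+t'}$ has no passage before $t$, because it lies in the given child. It has none in $[t,t')$, by minimality. So it is a child of $Y_{m'}$ of order at least $t$.

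(3) Let $t<t'$ be consecutive visits to $V$. Let $0\leq i<t'$ be maximal such that $Y_{m+t'-i}(z_i)$ contains $0$. This piece is a child of $V$ of order $t'-i$. Since it lies in $V$, we have $i\leq t$, and so $t'-t\leq q$.

If $V$ has at least two children, then $q$ is at least the time of the second return, so $q\geq2r(V)$. Suppose that $V$ has a single child $W$, of order $q$. Every point of $W$ first returns to $V$ at time $q$. In the argument above we therefore have $i=t$, and $z_{jq}\in W$ for all $j\geq0$. Now $f^q:W\to V\setminus\{0\}$ is a universal covering, so for $m'\geq m$ the preimage of $Y_{m'}$ in $W$ is connected. Hence if all the $z_{jq}$ lie in $Y_{m'}$, they all lie in $Y_{m'+q}$. By induction $0$ is periodic, a contradiction.
\end{proof}

\section{Proof of Lemma~\ref{lem:base}}\label{sec:base}

\begin{proposition}\label{prop:walls}
There is $m_0$ such that $\overline{Y_{m_0}}\cap\Gamma=\emptyset$.
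\end{proposition}

\begin{proof}
The map $f$ is a local homeomorphism and permutes the rays of $\Gamma$. So $f^{-m}(\Gamma)$ coincides with $\Gamma$ near each point of $\Gamma$. Each side of each ray is therefore adjacent to exactly one piece of depth $m$, and every piece whose closure meets $\Gamma$ arises in this way. If the proposition fails, then one side of one ray is adjacent to $Y_m$ for all $m$. Since $f^p$ preserves this side, $f^p(Y_{m+p})\subset Y_m$ for all $m$, and $0$ is periodic.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
The infimum is non-decreasing in $m$; suppose that it is bounded. By \eqref{eq:koebe}, there are $c\in(0,1)$ and points $y_m$ such that
\[
\D(y_m,c\delta_m)\subset Y_m,\qquad\text{where }\delta_m=\dist(y_m,\Gamma).
\]
Since $0$ is non-periodic, any fixed iterate of $f$ is injective on $Y_m$ for large $m$. In particular $c\delta_m\leq\pi$ for large $m$. Along a bounded subsequence of $(y_m)$, the $\delta_m$ would be bounded below by Proposition~\ref{prop:walls}, contradicting \eqref{eq:small}. So $y_m\to\infty$.

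Choose $\xi=\xi_m\in\Gamma$ with $|\xi-y_m|=\delta_m$. By \eqref{eq:ray}, $\inf_{i\geq0}\Re f^i(\xi)\to\infty$ as $m\to\infty$. So for large $m$, the numbers $\epsilon_i=\delta_m|(f^i)'(\xi)|$ satisfy $\epsilon_{i+1}\geq10\epsilon_i$. Let $i=i(m)$ be the first index with $\epsilon_i\geq1/100$. Since $f''/f'=1$, induction on $j$ gives the following on $\D(\xi,2\delta_m)$. For $j\leq i$, the value of $|(f^j)'|$ is within a factor $2$ of its value at $\xi$. For $j<i$, the image of this disk under $f^j$ has diameter less than $1/10$.

Suppose that $i(m)$ is bounded along a subsequence. By Koebe's theorem, $f^i(Y_m)$ contains a disk of radius $c\epsilon_i/8$ whose center is within $2\epsilon_i$ of $f^i(\xi)$. As $f$ is injective on this disk, $\epsilon_i$ is bounded. So the disk has radius at least $c/800$, and the real part of its center tends to $+\infty$. Its image then contains a disk of radius greater than $\pi$. Thus $f^{i+2}$ is not injective on $Y_m$, a contradiction.

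Hence $i(m)>m_0+p$ for large $m$. The segment $[y_m,\xi]$ contains a point $\xi'\in\partial Y_{m_0}$, and the orbits of $\xi$ and $\xi'$ stay within $1/10$ of each other for $m_0+p$ steps. Both $f^{m_0}(\xi)$ and $f^{m_0}(\xi')$ lie far out on rays of $\Gamma$. By \eqref{eq:ray}, the addresses of these rays agree in their first $p$ entries, so the rays coincide.

Now suppose that $j<m_0$, and that $f^{j+1}(\xi')$ lies on the ray through $f^{j+1}(\xi)$. Then it has a preimage on the ray through $f^j(\xi)$. By \eqref{eq:ray}, the imaginary part of this preimage is within $1$ of that of $f^j(\xi')$, so the two points are equal. By downward induction $\xi'\in\Gamma$, which contradicts Proposition~\ref{prop:walls}.
\end{proof}

\section{Proof of Lemma~\ref{lem:apriori}}\label{sec:apriori}

Throughout this section, $0$ is persistently recurrent.

\subsection{Construction of the nest}\label{sec:nest}
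By Lemma~\ref{lem:base}, we can choose $V_0=Y_{d_0}$ with $u_{V_0,Y_0}\geq3$. Let $V_{n+1}$ be the child of $V_n$ of largest order, and call this order $q_n$. Thus $V_n=Y_{d_n}$, where $d_{n+1}=d_n+q_n$. By Proposition~\ref{prop:children},
\begin{equation}\label{eq:nest}
r(V_{n+1})\geq q_n,\qquad q_{n+1}\geq2q_n,\qquad q_0+\dots+q_n\leq2q_n.
\end{equation}

\begin{definition}
Let $n\geq1$, and let $y\in V_n$ be a point of the singular orbit. Put $U_n(y)=Y_{d_{n+4}}(y)$. We say that $y$ is \emph{$n$-clean} if $U_n(y)$ has no passage in $[1,4q_{n-1}]$. In that case $f^{4q_{n-1}}$ is injective on $U_n(y)$.
\end{definition}

\begin{proposition}\label{prop:clean}
For every point $y\in V_n$ of the singular orbit, there is $0\leq s\leq4q_{n-1}$ such that $f^s(y)$ is an $n$-clean point of $V_n$.
\end{proposition}

\begin{proof}
If $U_n(y)$ has a passage $s\leq4q_{n-1}$, then $f^s(y)\in Y_{d_{n+4}-s}\subset V_{n+3}$. If $f^s(y)$ were not $n$-clean either, it would return to $V_{n+3}$ within time $4q_{n-1}$. This is impossible, since $r(V_{n+3})\geq q_{n+2}\geq8q_{n-1}$.
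\end{proof}

\subsection{Layers}
We now show that the region between a piece of the nest and a deeper piece contains pullbacks of many clean pairs from earlier levels.

\begin{proposition}\label{prop:layers}
Let $M\geq1$, $b=5M+1$ and $n>b$, and let $y\in V_n$ be a point of the singular orbit. For each of the $M$ indices $j\in J=\{n-b,n-b+5,\dots,n-6\}$, there is a time $t_j\leq4q_{n-1}$ such that $y_j=f^{t_j}(y)$ is a $j$-clean point of $V_j$, and the pieces
\[
W_j=Y_{t_j+d_j}(y),\qquad W_j'=Y_{t_j+d_{j+4}}(y)
\]
have the following properties.
\begin{enumerate}
\item $W_j$ has at most $b+5$ passages in $[1,t_j]$.
\item $V_n\supset W_{n-b}\supset W'_{n-b}\supset W_{n-b+5}\supset\dots\supset W_{n-6}\supset W'_{n-6}\supset Y_{d_n+q_{n-1}}(y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T=d_n-d_{n-b}\leq2q_{n-1}$. Then $V_n^{(T)}=V_{n-b}$, and $V_n$ has exactly $b$ passages in $[1,T]$. Let $t_j'\geq T$ be minimal with $f^{t_j'}(y)\in V_j$. By Proposition~\ref{prop:children}, $t_j'\leq T+q_j$. Proposition~\ref{prop:clean} gives $t_j\in[t_j',t_j'+4q_{j-1}]$ such that $y_j$ is $j$-clean. Thus
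\[
T\leq t_j\leq T+3q_j\leq4q_{n-1}.
\]

We have $t_j+d_j\geq T+d_{n-b}=d_n$, so $W_j\subset V_n$. Hence $W_j$ has at most $b$ passages in $[1,T]$. A passage in $(T,t_j]$ is a visit of the orbit of $y$ to $V_j$, so it lies in $[t_j',t_j]$. Since $r(V_j)\geq q_{j-1}$, there are at most five of these. This proves (1).

Next,
\[
t_j+d_{j+4}\leq T+3q_j+d_{j+4}\leq T+d_{j+5}.
\]
For $j<n-6$, the right side is at most $t_{j+5}+d_{j+5}$. For $j=n-6$, it equals $d_n+(d_{n-1}-d_{n-b})$, which is at most $d_n+2q_{n-2}\leq d_n+q_{n-1}$. This proves (2).
\end{proof}

In this situation write $u_j=u_{U_j(y_j),V_j}$, and choose $D$ such that $(b+5)\ell(D)\leq1/M$. Let $U\subset Y_{d_n+q_{n-1}}(y)$ be a piece. Suppose that $z\in U$ is $D$-far at all the passages in (1), for all $j\in J$. By (2) and Proposition~\ref{prop:transfer},
\begin{equation}\label{eq:sum}
u_{U,V_n}(z)\geq\sum_{j\in J}u_{W_j',W_j}(z)\geq\sum_{j\in J}u_j\big(f^{t_j}(z)\big)-1.
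\end{equation}

\subsection{The area estimate}
Let
\[
\mathcal A_n=\sup\big\{\area_{V_n}\Fat(U_n(y),V_n): y\text{ is $n$-clean}\big\}.
\]

\begin{proposition}\label{prop:finite}
$\mathcal A_n<\infty$ for all sufficiently large $n$.
\end{proposition}

\begin{proof}
Take $n$ so large that $d_0+q_0\leq2q_{n-1}$, and let $y$ be $n$-clean. Choose $t\in[d_n,d_n+q_0]$ with $f^t(y)\in V_0$. Then $t\leq k:=4q_{n-1}$ and $t+d_0\leq d_{n+4}$. The piece $W=Y_t(y)$ satisfies $U_n(y)\subset W\subset V_n$ and $W^{(t)}=Y_0$, and we have $f^t(U_n(y))\subset V_0$.

Choose $D$ with $k\ell(D)\leq1$. By Proposition~\ref{prop:transfer}(1), $u_{U_n(y),V_n}\geq2$ at every point that is $D$-far at all passages of $W$. So $\Fat(U_n(y),V_n)$ consists of points with a $D$-near passage. Since $f^t$ is injective on $U_n(y)$ and $\rho_{V_n}\leq\rho_W$, this set has area at most $C(k,D)$.
\end{proof}

\begin{proposition}\label{prop:recursion}
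There are absolute constants $b$ and $C_1$ such that for all $n>b$,
\[
\mathcal A_n\leq C_1+\tfrac12\max_{n-b\leq j<n}\mathcal A_j.
\]
\end{proposition}

\begin{proof}
Fix $M$ such that $2e^{2-R(4/M)}\leq1/2$, and take $b$ and $D$ as in \eqref{eq:sum}. Let $y$ be $n$-clean, let $U=U_n(y)$, and apply Proposition~\ref{prop:layers}. Each $f^{t_j}$ is injective on $U$. So the points of $U$ that are $D$-near at a passage in $[1,t_j]$ of some $W_j$ have $V_n$-area at most $C_1:=M\,C(b+5,D)$.

Let $E$ be the set of the remaining points of $\Fat(U,V_n)$. By \eqref{eq:sum}, $\sum_j u_j(f^{t_j}(z))\leq2$ for $z\in E$. Hence each $z\in E$ belongs to at least half of the sets
\[
E_j=\{z\in E: u_j(f^{t_j}(z))\leq4/M\},\qquad j\in J.
\]
On $E_j$ we have $\rho_{V_n}\leq\rho_{W_j}\leq e\,(f^{t_j})^*\rho_{V_j}$. Since $f^{t_j}$ is injective there and $y_j$ is $j$-clean, Proposition~\ref{prop:gain} gives
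\[
\area_{V_n}E_j\leq e^2\area_{V_j}\{u_j\leq4/M\}\leq e^{2-R(4/M)}\mathcal A_j.
\]
Therefore $\area_{V_n}E\leq\frac2M\sum_{j\in J}\area_{V_n}E_j\leq\frac12\max_{j\in J}\mathcal A_j$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
By Propositions~\ref{prop:finite} and \ref{prop:recursion}, $\limsup\mathcal A_n\leq2C_1$. Choose $\varepsilon_0$ such that a hyperbolic ball of radius $R(\varepsilon_0)$ has area greater than $3C_1$, and apply Proposition~\ref{prop:gain}(1).
\end{proof}

\section{Proof of Lemma~\ref{lem:thin}}\label{sec:thin}

\begin{definition}\label{def:thin}
Let $V=Y_m$, and let $A$ be its first child. We say that $V$ is \emph{$(k,D)$-thin} if there are at most $k$ pairs $(W_j,t_j)$, where $W_j$ is a piece with $A\subset W_j\subset V$ and $t_j\leq\dep W_j$, such that:
\begin{enumerate}
\item $t_j\leq k\,r(V)$, and $W_j$ has at most $k$ passages in $[1,t_j]$. We call these the \emph{marked} passages.
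\item $u_{A,V}(y)\geq10$ for every $y\in A$ that is $D$-far at all marked passages.
\end{enumerate}
\end{definition}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
Suppose first that $0$ is persistently recurrent. Fix $M\geq11/\varepsilon_0$, take $b$ and $D$ as in \eqref{eq:sum}, and put $k=b+5$. Let $n$ be large, and apply Proposition~\ref{prop:layers} to $y=0$. We have $t_j\leq4q_{n-1}\leq4r(V_n)$. The first child $A$ of $V_n$ has order at least $r(V_n)\geq q_{n-1}$, so $A\subset Y_{d_n+q_{n-1}}$. By \eqref{eq:sum} and Lemma~\ref{lem:apriori}, $u_{A,V_n}\geq M\varepsilon_0-1\geq10$ at every point that is $D$-far at all marked passages. So $V_n$ is $(k,D)$-thin for all large $n$.

Otherwise, by Proposition~\ref{prop:children}, every sufficiently deep piece $Y_m$ has infinitely many children. By Lemma~\ref{lem:base}, there is $m_1$ with $u_{Y_{m_1},Y_0}\geq11$. Choose a large $m$ such that $z_m\in Y_{m_1}$ and $r(Y_m)\geq m_1$. The first child $A$ of $V=Y_m$ then satisfies $f^m(A)\subset Y_{m_1}$. Take the single pair $(V,m)$, put $k=m$, and choose $D$ with $k\ell(D)\leq1$. By Proposition~\ref{prop:transfer}(1), $V$ is $(k,D)$-thin.
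\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:main}

Suppose that $\mu$ is an invariant line field. Fix a point $x$ that does not escape, whose orbit avoids $\Gamma$, and such that
\begin{equation}\label{eq:leb}
|\mu(x)|=1,\qquad\int_{\D(x,r)}|\mu-\mu(x)|=o(r^2)\quad\text{as }r\to0.
\end{equation}
Almost every point of $\{\mu\neq0\}$ has these properties, and they pass to forward images. We write $x_t=f^t(x)$. A domain containing $x_t$ \emph{pulls back} if it carries a univalent branch of $f^{-t}$ sending $x_t$ to $x$.

\subsection{Orbits that stay away from the singular value}

\begin{proposition}\label{prop:away}
It is impossible that both of the following hold.
\begin{enumerate}
\item The points $x_t$, $t\geq1$, stay outside a neighborhood of $0$.
\item There are $V=Y_m$ and $c>0$ such that $\B_V(x_t,c)$ pulls back for all but finitely many of the times $t$ with $x_t\in V$.
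\end{enumerate}
In particular, the orbit of $x$ visits every $Y_m$ infinitely often.
\end{proposition}

\begin{proof}
Assume (1) and (2). If there are only finitely many visits to $V$, replace $x$ by a forward image so that there are none. The piece $Y_m(x_t)$ can be pulled back conformally along the orbit as far as the last visit to $V$ up to time $t$, where the pullback lies in $V$. If there is no visit, it can be pulled back to time $0$. So the ball of radius $c$ about $x_t$ in $Y_m(x_t)$ pulls back for all large $t$.

By (1), there is $c_1>0$ such that $\dist_Z(x_t,0)\geq2c_1$ for every piece $Z$ containing $x_t$ and $0$. Thus on a ball of radius at most $c_1$ about $x_t$ in any piece, the branch of $f^{-1}$ along the orbit is defined, and it expands by at most $e^{\ell(c_1)}$. Applying this $m$ times, we find $c'>0$ such that the ball of radius $c'$ about $x_t$ in $Y_0(x_t)$ pulls back for all large $t$.

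By (1), $\Re x_t$ is bounded below. We claim that there is a sequence of times $t\to\infty$ along which $\Re x_t$ is bounded and $\dist(x_t,\Gamma)$ is bounded below. Suppose that the orbit is unbounded. Since it does not escape, for every large $S$ there are infinitely many $t$ with $|x_t|>S\geq|x_{t+1}|$. At these times $\Re x_t\leq\log(S/|\lambda|)$, so $|\Im x_t|\geq S/2$. The claim follows, because imaginary parts are bounded on $\Gamma$. Suppose instead that the orbit is bounded and $\dist(x_t,\Gamma)\to0$. Its limit set is then a compact invariant subset of $\Gamma$, so it consists of landing points. An orbit that converges to a repelling cycle must land on it, and we have excluded this.

Along these times, a Euclidean disk of fixed radius about $x_t$ pulls back. Translate by multiples of $2\pi i$ and pass to a subsequence, so that the centers converge. By Koebe's theorem, the pullbacks of slightly smaller disks shrink to $x$ with bounded distortion. By \eqref{eq:leb}, there is a disk $\Delta$ on which $\mu=\overline{h'}/h'$ almost everywhere, for some univalent function $h$.

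The forward images of $\Delta$ cover $f(\C)=\C^*$, and $f$ has no critical points. So $\mu$ has this form near every point of $\C$. The local functions $h$ are unique up to $h\mapsto\alpha h+\beta$ with $\alpha\in\R\setminus\{0\}$. By the monodromy theorem, $h$ extends to a locally univalent entire function, and by invariance $h\circ f=\alpha h+\beta$ for some $\alpha\neq0$. Hence $h$ identifies any two points that are identified by an iterate of $f$. So $h$ is not injective on any disk, a contradiction.
\end{proof}

\subsection{Inverse branches near the singular value}
Let $\Omega$ be a piece, and let $s$ be a passage of $\Omega$ with at most $k$ passages before it. Let $\psi:\Omega^{(s)}\to\D$ be a Riemann map with $\psi(0)=0$, and define
\[
G:\Omega\to\Hh\qquad\text{by}\qquad e^{-G}=\psi\circ f^s.
\]
Thus $G$ is $f^{s-1}$ followed by a conformal isomorphism $\Omega^{(s-1)}\to\Hh$. On $\Omega$ we have $\mu=G^*\nu$, where $\nu$ is a $2\pi i$-periodic line field on $\Hh$. Each earlier passage contributes one singular value of $G$, namely the image of $0$. Let $\Sigma\subset\Hh$ be the set of these values. Then $|\Sigma|\leq k$, and $G$ is a covering over $\Hh\setminus\Sigma$.

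\begin{proposition}\label{prop:affine}
For every $k$ there are $a_*\geq1$, $\Lambda\geq10$ and $\eta>0$ with the following property. Let $G$ be as above, and let $w\in\Hh$ with $a=\Re w\geq a_*$. Let $g$ be a branch of $G^{-1}$ on $\B_\Hh(w,2)$, and let $\chi$ be a branch of $f^{-t}$, $t\geq0$, on $\B_\Omega(g(w),\Lambda)$. Put $\phi=\chi\circ g$ and $\sigma=a|\phi'(w)|$, and suppose that
\begin{equation}\label{eq:flat}
\int_{\phi(\B_\Hh(w,1))}|\mu-\mu(x)|\leq\eta\sigma^2.
\end{equation}
Then $g$ and $\phi$ extend univalently to $\B_\Hh(w,3)$, and $|\phi'/\phi'(w)-1|\leq1/100$ there.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples with $a_n\to\infty$, $\Lambda_n\to\infty$ and $\eta_n\to0$. Apply an affine automorphism of $\Hh$ that sends $w_n$ to $1$. In the new coordinate $\zeta$, the line field $\nu_n$ has period $2\pi i/a_n$. Let $h_n$ be $\phi_n$, composed with an affine map so that $h_n(1)=0$ and $h_n'(1)=1$. Pass to a subsequence such that $h_n$ converges to a univalent map $h$ on $\B_\Hh(1,1)$, and the sets $\Sigma_n$ converge in the sphere to a finite set $\Sigma$.

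We have $\nu_n=\phi_n^*\mu$. By \eqref{eq:flat}, a subsequence of $\nu_n$ converges locally in $L^1$ to a constant multiple of $\overline{h'}/h'$ of modulus one. Since the periods tend to $0$, the harmonic function $\arg h'$ depends only on $\Re\zeta$. Therefore
\[
h'(\zeta)=e^{i\beta(\zeta-1)}\quad\text{for some }\beta\in\R.
\]
In particular $h$ is entire.

Let $P$ be a large ball $\B_\Hh(1,R)$ whose boundary avoids $\Sigma$. Choose a path in $\overline P\setminus\Sigma$ that starts in $\B_\Hh(1,1)$, runs to $\partial P$, and then goes once around $\partial P$. Cover it by a finite chain of disks with closures in $\Hh\setminus\Sigma$. For large $n$, the branch $g_n$ continues univalently along this chain. Its values stay at bounded $\Omega_n$-distance from $g_n(1)$, so they lie in the domain of $\chi_n$. By Koebe's theorem, applied to one disk after another, all the resulting continuations of $h_n$ converge to $h$.

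The two branches of $g_n$ obtained before and after going around $\partial P$ therefore have overlapping images for large $n$. Being branches of the same inverse on the same disk, they coincide. So $\partial P$ lifts to a Jordan curve in $\Omega_n$ that $G_n$ maps homeomorphically onto $\partial P$. By the argument principle, $G_n$ maps the interior of this curve conformally onto $P$. The inverse map extends $g_n$.

Since $R$ is arbitrarily large, $h$ is a locally uniform limit of univalent maps on all of $\Hh$. If $\beta\neq0$, then $h$ has the real period $2\pi/\beta$, which is impossible. So $h'\equiv1$, and the conclusion holds for large $n$. This is a contradiction.
\end{proof}

Next we apply Proposition~\ref{prop:affine} repeatedly, doubling the real part of $w$ at each step.

\begin{proposition}\label{prop:growth}
Given $k$ and $L$, for every sufficiently large $\Theta$ there is $m_*$ with the following property. Let $t\geq0$, and let $\Omega$ be a piece containing $y=x_t$, with $t+\dep\Omega\geq m_*$. Suppose that $y$ is $\Theta$-near at a passage $s$ of $\Omega$, that there are at most $k$ earlier passages, and that $y$ is $\Theta$-far at all of them. Then:
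\begin{enumerate}
\item $t\neq0$.
\item Suppose that $\Omega\subset A\subset V$ are pieces, that $\B_V(y,\Theta/2)$ pulls back, and that $\B_A(y,1.2\,\Theta)\subset\B_V(y,\Theta/4)$. Then there is an open set $E\subset A$ with $\area_VE\geq L$, on which $f^{s-1}$ is injective and $u_{A,V}<10$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $a_*,\Lambda,\eta$ from Proposition~\ref{prop:affine}, and let $N=\lceil10^5L\rceil$. We take $\Theta$ large in terms of $k$, $a_*$, $\Lambda$ and $N$. For (1), assume that $t=0$ and let $\chi=\id$. For (2), let $\chi$ be the branch of $f^{-t}$ on $\B_V(y,\Theta/2)$ with $\chi(y)=x$. In both cases $\chi$ is univalent on $\B_\Omega(y,1.2\,\Theta)$.

\medskip
\noindent\emph{The first point.}
Since $y$ is $\Theta$-near at $s$, we have $\Re G(y)\geq e^{-\Theta}$. Moving horizontally to the right from $G(y)$, we find a point $w_0$ with
\[
\Re w_0\geq a_*,\qquad\dist_\Hh(w_0,\Sigma)>2,\qquad\dist_\Hh(G(y),w_0)\leq\Theta+\log a_*+4k+1.
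\]

There is an absolute constant $C_0$ such that $\dist_{\D\setminus\{0\}}\leq\dist_\D+C_0$ for pairs of points outside $\B_\D(0,1)$. To see this, follow the geodesic, making a detour along $\partial\B_\D(0,1)$ if necessary, and use $\ell(D)=O(e^{-2D})$.

We lift $w_0$ backwards one step at a time, always choosing the preimage closest to the orbit of $y$. At each earlier passage, the image of $y$ is at distance more than $\Theta$ from $0$. The lift of $w_0$ is at distance more than $2$ from $0$, because holomorphic maps do not increase distances and $\dist_\Hh(w_0,\Sigma)>2$. So each passage adds at most $C_0$ to the distance between the two points. We obtain $y_0\in\Omega$ with
\[
G(y_0)=w_0,\qquad\dist_\Omega(y,y_0)\leq1.1\,\Theta.
\]

Let $g$ be the branch of $G^{-1}$ on $\B_\Hh(w_0,2)$ with $g(w_0)=y_0$, and let $\phi=\chi\circ g$. Let $w_l$ be the point with the same imaginary part as $w_0$ and with real part $a_l=2^l\Re w_0$. As long as $g$ and $\phi$ extend to $w_l$, we write
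\[
y_l=g(w_l),\qquad \xi_l=\phi(w_l),\qquad\sigma_l=a_l|\phi'(w_l)|.
\]
By the Schwarz lemma and \eqref{eq:ball}, the derivative of $g$ at $w_0$ has norm between $1$ and $4/3$ in the metrics of $\Hh$ and $\Omega$. Koebe's theorem, applied to $\chi$ on $\B_\Omega(y,1.2\,\Theta)$, gives $K=K(\Theta)\geq1$ such that
\[
|\xi_0-x|\leq K\sigma_0,\qquad\sigma_0\leq K\dist\big(x,\partial Y_{t+\dep\Omega}(x)\big).
\]

By \eqref{eq:leb} and Koebe's theorem, we can choose $r_0<1/(3K+6)$ such that \eqref{eq:flat} holds whenever $\sigma\leq r_0$ and $|\phi(w)-x|\leq(K+2)\sigma$. By \eqref{eq:small}, we can choose $m_*$ such that no piece of depth at least $m_*$ contains a disk of radius $r_0/(10K)$ centered in $\D(x,1)$. In particular, $\sigma_0\leq r_0$.

\medskip
\noindent\emph{The inductive step.}
Suppose that $g$ is defined on $\B_\Hh(w_l,2)$, and that
\begin{equation}\label{eq:ind}
\sigma_0\leq\sigma_l\leq r_0,\qquad|\xi_l-\xi_0|\leq1.2\,\sigma_l.
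\end{equation}
If $\chi$ is defined on $\B_\Omega(y_l,\Lambda)$, then Proposition~\ref{prop:affine} applies at $w_l$. So $g$ extends to $\B_\Hh(w_l,3)\supset\B_\Hh(w_{l+1},2)$, and
\[
1.9\,\sigma_l\leq\sigma_{l+1}\leq2.1\,\sigma_l,\qquad|\xi_{l+1}-\xi_l|\leq1.01\,\sigma_l,\qquad\dist_\Omega(y_l,y_{l+1})\leq\tfrac43\log2<1.
\]
Thus $|\xi_{l+1}-\xi_0|\leq1.2\,\sigma_{l+1}$ and $\xi_{l+1}\in\D(x,1)$. The image of $\phi$ lies in a piece of depth at least $m_*$, and it contains $\D(\xi_{l+1},\sigma_{l+1}/8)$. So $\sigma_{l+1}\leq r_0$, and \eqref{eq:ind} holds for $l+1$.

If $t=0$, then $\chi$ is defined everywhere and the induction never stops. But then $\sigma_l\to\infty$, which contradicts \eqref{eq:ind}. This proves (1).

\medskip
\noindent\emph{Proof of (2).}
Let $Q=\chi(\B_V(y,\Theta/2))$ and $\delta=\dist(\xi_0,\partial Q)$. We have $y_0\in\B_V(y,\Theta/4)$, so the induction continues as long as $\dist_V(y_0,y_l)\leq\Theta/4-\Lambda$.

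If $\sigma_{l-1}<\delta/10$, then $|\xi_l-\xi_0|<\delta/3$, and so $\dist_V(y_0,y_l)\leq\dist_Q(\xi_0,\xi_l)<1$. Hence the induction reaches a first index $l_0$ with $\sigma_{l_0}\geq\delta/10$, and $\dist_V(y_0,y_{l_0})<1$. Each further step moves $y_l$ by less than $1$. Since $\Theta$ is large, the induction continues up to $l_0+N$.

For $l_0\leq l<l_0+N$, let $\Delta_l=\D(w_l,a_l/10)$. These disks are pairwise disjoint, and $g(\Delta_l)\subset\B_V(y,\Theta/2-2)$. For $w\in\Delta_l$ we have
\[
\dist(\phi(w),\partial Q)\leq\delta+1.4\,\sigma_l\leq12\,\sigma_l.
\]
By \eqref{eq:ball} and \eqref{eq:koebe},
\[
\rho_V(g(w))\,|g'(w)|\geq\tfrac34\,\rho_Q(\phi(w))\,|\phi'(w)|\geq\frac1{50a_l}.
\]
On the other hand, $g$ maps $\D(w_l,a_l/2)$ into $A$, so $\rho_A(g(w))\,|g'(w)|\leq5/a_l$. Hence $u_{A,V}\leq\log250<10$ on $g(\Delta_l)$, and $\area_Vg(\Delta_l)\geq10^{-5}$.

Let $E$ be the union of these $N$ sets. The map $G$ is injective on $E$, and therefore so is $f^{s-1}$.
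\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose first that $0$ is not recurrent, and choose $V=Y_m$ to which it never returns. If $x_t\in V$, then $Y_{m+t}(x)$ has no passage before $t$. By Proposition~\ref{prop:growth}(1), there is $\Theta>1$ such that $\dist_V(x_t,0)>\Theta$ at all sufficiently late visits. At these visits $\B_V(x_t,1)$ pulls back. This contradicts Proposition~\ref{prop:away}.

Now suppose that $0$ is recurrent. Take $k$ and $D$ from Lemma~\ref{lem:thin}, and increase $D$ so that $e^{\ell(D)}\leq3/2$. Apply Proposition~\ref{prop:growth} with $2k+2$ in place of $k$ and with $L=k\,C(k,D)+1$. This gives $\Theta\geq100D$ and $m_*$.

\medskip
\noindent\emph{Visits to a first child.}
Let $V=Y_m$ be a $(k,D)$-thin piece with first child $A$. Every component of $f^{-t}(V)$, $t\geq1$, that contains $0$ lies in $A$. Hence, if $x_t\in V$, every passage of $Y_{m+t}(x)$ before $t$ is a visit of the orbit of $x$ to $A$. Moreover, $r(A)\geq\dep A-m$ by Proposition~\ref{prop:children}(1). So the pullback of $V$ from one visit to $A$ to the previous one lies in $A$.

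We claim that we can choose $V$, and a visit $\tau_0\geq1$ to $A$, such that
\begin{equation}\label{eq:start}
m+\tau_0\geq m_*,\qquad Y_{m+\tau_0}(x)\text{ has at most one passage before }\tau_0.
\end{equation}
If there are thin pieces of arbitrarily large depth, take $m\geq m_*$ and let $\tau_0$ be the first visit to $A$. Otherwise, let $V$ be a thin piece with infinitely many children, and choose a child $W$ of order $q\geq m_*$. Let $\tau\geq1$ be the first visit to $W$, and let $\tau_0$ be the first visit to $A$ with $\tau_0\geq\tau+q$. Then $Y_{m+\tau_0}(x)$ has no passage before $\tau$, by the choice of $\tau$. It has none in $(\tau,\tau+q)$, because $W$ is a child. It has none in $[\tau+q,\tau_0)$, by the choice of $\tau_0$. This proves the claim.

Let $\tau_0<\tau_1<\cdots$ be the visits to $A$ from $\tau_0$ on. We form an ordered list of pairs $(\tau,Z)$, where $Z$ is a piece containing $0$ and $x_\tau$.
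\begin{itemize}
\item If $Y_{m+\tau_0}(x)$ has a passage $\tau<\tau_0$, the list begins with $(\tau,Y_{m+\tau_0-\tau})$.
\item Then, for $i=0,1,2,\dots$, we list the entries of the $i$th visit. These are $(\tau_i,V)$, followed by the pairs $(\tau_i+s,W_j^{(s)})$ for all marked passages $s$ of the pieces $W_j$, in order of increasing $s$.
\end{itemize}
Call an entry \emph{near} if $\dist_Z(x_\tau,0)\leq\Theta$.

\medskip
\noindent\emph{Before the first near entry.}
Suppose that no entry is near, up to and including those of the $i$th visit. We claim that
\begin{equation}\label{eq:claim}
\B_A(x_{\tau_i},1.2\,\Theta)\subset\B_V(x_{\tau_i},\Theta/4),\qquad\B_V(x_{\tau_i},\Theta/2)\text{ pulls back}.
\end{equation}
Every point of $\B_A(x_{\tau_i},\Theta-D)$ is $D$-far at all marked passages, so $u_{A,V}\geq10$ there. A geodesic of $A$ from $x_{\tau_i}$ of length at most $1.2\,\Theta$ therefore has $V$-length at most $e^{-10}\Theta+0.2\,\Theta+D<\Theta/4$. This gives the inclusion.

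The ball $\B_V(x_{\tau_i},\Theta/2)$ is at distance more than $D$ from $0$. So the branch of $f^{-1}$ along the orbit is defined on it, and expands by at most $3/2$. If $i\geq1$, pulling back to time $\tau_{i-1}$ takes the ball into $\B_A(x_{\tau_{i-1}},3\Theta/4)$, and we conclude by induction. If $i=0$, the pullback has radius at most $3\Theta/4$ at the one possible earlier passage. It avoids $0$ there, since that entry is not near. This proves \eqref{eq:claim}.

If no entry at all is near, then the orbit of $x$ stays away from $0$, and \eqref{eq:claim} contradicts Proposition~\ref{prop:away} for the piece $A$.

\medskip
\noindent\emph{The first near entry.}
Let $(\tau,Z)$ be the first near entry. If it belongs to the $i$th visit with $i\geq k+1$, put $t=\tau_{i-k-1}$. In all other cases put $t=0$. Let $s=\tau-t$, and let $\Omega$ be the piece containing $x_t$ with $\Omega^{(s)}=Z$. By \eqref{eq:start}, $t+\dep\Omega\geq m_*$.

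Each passage of $\Omega$ before $s$ is of one of three kinds: the extra passage in \eqref{eq:start}, one of at most $k+1$ visits to $A$, or one of at most $k$ marked passages of a single piece $W_j$. In each case it corresponds to an earlier entry of the list, and the image of $\Omega$ lies in the piece of that entry. So there are at most $2k+2$ such passages, and $x_t$ is $\Theta$-far at all of them.

By Proposition~\ref{prop:growth}(1), $t\neq0$. Hence $t=\tau_{i-k-1}$ and $\Omega\subset A$, and \eqref{eq:claim} holds at time $t$. Proposition~\ref{prop:growth}(2) gives a set $E\subset A$ with $\area_VE\geq L$, on which $u_{A,V}<10$ and $f^{s-1}$ is injective. Since $V$ is thin, every point of $E$ is $D$-near at some marked passage. Moreover,
\[
s-1\geq(k+1)\,r(V)-1\geq t_j
\]
for each pair $(W_j,t_j)$ in Definition~\ref{def:thin}, so each $f^{t_j}$ is injective on $E$. By Proposition~\ref{prop:transfer}(2), $\area_VE\leq k\,C(k,D)<L$. This contradiction completes the proof.
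\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Let $\lambda$ be a stable parameter whose cycles are all repelling. The Julia set is $\C$, and it moves holomorphically near $\lambda$. So $p_\lambda$ is quasiconformally conjugate to $p_{\lambda'}$ for all nearby $\lambda'$ \cite{MSS,EL}. For $\lambda'\neq\lambda$ these maps are not affinely conjugate. The Beltrami coefficient of the conjugacy is therefore nonzero on a set of positive area, and dividing it by its modulus on this set gives an invariant line field. By Theorem~\ref{thm:A}, $p_\lambda$ is not finitely renormalizable.

The corollary follows, since all cycles are repelling in a non-hyperbolic stable component, and every point of the bifurcation locus is a limit of hyperbolic parameters; see \cite{RS}.
\end{proof}

\end{document}
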